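\documentclass[oneside,english]{amsart}
\usepackage{amssymb}
\usepackage{babel}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\hkr}{h_{\mathrm{Kr}}}
\newcommand{\hpa}{h_{\mathrm{Pa}}}
\newcommand{\hbi}{h_{\mathrm{bi}}}
\newcommand{\hjo}{h_{\mathrm{jo}}}
\newcommand{\eps}{\varepsilon}

\title[The weak Pinsker property for infinite transformations]{Sinai's theorem and the weak Pinsker property for infinite transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\subjclass[2020]{37A40, 37A35, 37A05, 28D20}
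\begin{abstract}
We determine how much of the entropy of an ergodic infinite-measure-preserving transformation can be split off as a Bernoulli shift.
Let $h$ be Krengel entropy or Poisson entropy. If $T$ is similar to $S$ and $h(S)<t<h(T)$, then $T$ is a Bernoulli extension of a factor of entropy $t$ (Theorem~\ref{thm:main}).
It follows that a finite entropy is the sum of a similarity invariant and of a two-sided analogue of Parry's entropy, which measures the Bernoulli part (Theorems~\ref{thm:bilateral} and~\ref{thm:decomposition}).
The similarity invariant can carry all the entropy: we construct $K$-automorphisms with minimal self-joinings whose Parry, Krengel and Poisson entropies have any prescribed common value in $(0,\infty]$ (Theorem~\ref{thm:prime}).
These transformations have no proper factor. This answers negatively the question of Danilenko and Rudolph on factors of small Krengel entropy.
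\end{abstract}

\maketitle

\section{Introduction}

How much of the entropy of an infinite-measure-preserving transformation comes from independent random variables?
For an ergodic probability-preserving transformation, all of it does. Sinai \cite{Sinai} found Bernoulli factors of full entropy, and Austin \cite{Austin} proved Thouvenot's weak Pinsker conjecture: the system is the product of a Bernoulli shift and a system of arbitrarily small entropy.
In infinite measure there are three entropies: those of Krengel \cite{Krengel} and Parry \cite{Parry}, and the entropy of the Poisson suspension. Janvresse, Meyerovitch, Roy and de la Rue \cite{JMRR} proved that they agree for quasi-finite transformations. They also identified relative Poisson entropy with the relative Krengel entropy of Danilenko and Rudolph \cite{DR}.

Structure theorems relative to a factor pass to infinite measure by inducing. But they need a factor to start from, and the trivial $\sigma$-algebra is not $\sigma$-finite. Danilenko and Rudolph asked whether factors of arbitrarily small entropy always exist. The paper \cite{JMRR} ends with this question, and points out that even the existence of a factor of finite entropy is unknown. For Poisson entropy, small factors do not exist in the example of Janvresse and de la Rue \cite{JR}, which has zero Krengel entropy and positive Poisson entropy. That example leaves open the question for Krengel entropy, and gives no indication of what should replace the theorems of Sinai and Austin.

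We show that the only obstruction to these theorems lies in the similarity class. Here two transformations are similar if they have a common extension \cite{Aaronson}. Our main result (Theorem~\ref{thm:main}) is the following, where $h$ is either Krengel or Poisson entropy:
\begin{quote}
\emph{If $T$ and $S$ are similar ergodic transformations and $h(S)<t<h(T)$, then $T$ is a Bernoulli extension of a factor of entropy $t$.}
\end{quote}
No assumption is made on return times. The range of $t$ is optimal up to its endpoints, since every factor of $T$ is similar to $T$. Among probability-preserving systems one may take the one-point system for $S$, and the statement becomes Austin's theorem. The closest earlier result in infinite measure is \cite[Proposition~12.4]{JMRR}, which says that the existence of a factor of zero Poisson entropy is a similarity invariant.

The part of the entropy which splits off has an intrinsic expression. We call \emph{bilateral entropy} the quantity
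\[
\hbi(T):=\sup_\alpha H_\mu\Bigl(\alpha\Bigm|\bigvee_{n\ne0}T^{-n}\alpha\Bigr),
\]
where $\alpha$ ranges over finite partitions with only one atom of infinite measure. It is the supremum of the entropies of the Bernoulli shifts which can be split off from $T$ (Theorem~\ref{thm:bilateral}). When $T$ is similar to a system of finite entropy, we obtain (Theorem~\ref{thm:decomposition})
\[
h(T)=\hbi(T)+\inf\{h(S):\ S\text{ similar to }T\}.
\]
On such similarity classes, $\hbi$ is the smallest invariant satisfying the Abramov--Rokhlin addition formula, and it has the weak Pinsker property.

The last term vanishes for quasi-finite transformations, but not in general. In Section~\ref{sec:prime} we construct a transformation $T$ with minimal self-joinings such that $T$ and $T^{-1}$ are $K$-automorphisms, and whose Parry, Krengel and Poisson entropies are all equal to a prescribed $h\in(0,\infty]$ (Theorem~\ref{thm:prime}). It has no proper factor. So a $K$-automorphism need not split off any Bernoulli shift, even when its three entropies are finite and equal. The question of Danilenko and Rudolph has a negative answer, and there may be no factor of finite entropy at all.

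The main work in Theorem~\ref{thm:main} is to produce a factor of $T$; Austin's theorem is only used afterwards. The difficulty is that the entropy of the factor generated by a set is not continuous in the set, because return times may have infinite entropy. We get around it with an auxiliary invariant, introduced in Section~\ref{sec:joining}, and a derandomization procedure, carried out in Section~\ref{sec:descent}. In Section~\ref{sec:remarks} we also prove that quasi-finiteness passes to factors, which was left open in \cite{JMRR}.

\section{Factors, similarity and relative entropy}\label{sec:prelim}

A \emph{system} is an invertible, conservative, measure-preserving transformation of a standard $\sigma$-finite space, all of whose ergodic components are infinite. Throughout, $(X,\B,\mu,T)$ is an \emph{ergodic} system. A \emph{factor} is an invariant $\sigma$-finite sub-$\sigma$-algebra, which we identify with the quotient system. Factors are non-atomic and aperiodic. If $(\Omega,m,R)$ is an extension of $T$, we regard $\B$ as a factor of $\Omega$. A set $B$ of finite positive measure in an ergodic system generates a factor, denoted by $\widehat B$. We write $\phi_B$ for the first return time to $B$ and $T_B$ for the induced map. Results of \cite{JMRR} are numbered as in the arXiv version.

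Two ergodic systems are \emph{similar} if they are factors of the same ergodic system. The definition in \cite[Chapter~3]{Aaronson} also allows one of the measures to be multiplied by a constant. Since entropy is proportional to the measure, we lose nothing by performing this multiplication beforehand.

Two extensions of a system have a relatively independent joining over it, which need not be ergodic. If $\F$ is an ergodic factor of $(\Omega,m,R)$, decomposing the map induced on a set $A\in\F$ of finite positive measure gives
\begin{equation}\label{eq:ergdec}
m=\int m_\omega\,dP(\omega),
\end{equation}
where $P$ is a probability and the $m_\omega$ are ergodic. Almost every $m_\omega$ agrees with $m$ on $\F$, and on any other given ergodic factor containing $A$. In particular, similarity is transitive.

A finite partition $\alpha$ is \emph{local} if it has only one atom of infinite measure. The complement of this atom is the \emph{core} of $\alpha$. We put
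\[
\alpha^+:=\bigvee_{n\ge1}T^{-n}\alpha,\qquad \alpha^{\pm}:=\bigvee_{n\ne0}T^{-n}\alpha,\qquad \widehat\alpha:=\bigvee_{n\in\ZZ}T^{-n}\alpha .
\]
For a $\sigma$-finite $\sigma$-algebra $\C$, the conditional entropy
\[
H_\mu(\alpha\mid\C):=\int\sum_{a\in\alpha}-\mu(a\mid\C)\log\mu(a\mid\C)\,d\mu
\]
is a decreasing function of $\C$. Krengel entropy is $\hkr(T)=\mu(A)h(T_A)$, for any $A$ of finite positive measure. Parry entropy $\hpa(T)$ is the supremum of $H_\mu(\C\mid T^{-1}\C)$ over the $\sigma$-finite $\C$ with $T^{-1}\C\subset\C$. Poisson entropy is the entropy $h(T_*)$ of the Poisson suspension. One has $\hpa\le\hkr$ \cite[Theorem~10.11]{Parry} and $\hpa(T)\le h(T_*)$ \cite[Theorem~5.2]{JMRR}.

Let $\F$ and $\G$ be factors of a system $(\Omega,m,R)$, and let $C\in\G$ be a set of finite measure which meets almost every orbit. The \emph{relative entropy} $h(\F\mid\G)$ is $m(C)$ times the entropy of $R_C$ on $(\F\vee\G)\cap C$ relative to $\G\cap C$. It does not depend on $C$; see \cite{DR} and \cite[Proposition~7.1]{JMRR}. By inducing, the following properties reduce to classical ones.
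\begin{enumerate}
\item[(R1)] $h(\F\vee\F'\mid\G)=h(\F\mid\G)+h(\F'\mid\F\vee\G)$, and $h(\F\mid\G)$ is increasing in $\F$ and decreasing in $\G$. Hence $h(\F\mid\G)\le h(\F\mid\HH)+h(\HH\mid\G)$.
\item[(R2)] If $\F$ and $\G$ contain $\HH$ and are relatively independent over it, then $h(\F\mid\G)=h(\F\mid\HH)$.
\item[(R3)] If $\alpha$ is a local partition with core in $\G$, then $h(\alpha\mid\G):=h(\widehat\alpha\mid\G)$ equals $H_m(\alpha\mid\alpha^+\vee\G)$. The supremum of these numbers over the $(\F\vee\G)$-measurable $\alpha$ is $h(\F\mid\G)$.
\item[(R4)] If $\alpha$ and $\alpha'$ have $q$ atoms and the same core $C\in\G$, and differ on a set of measure at most $\delta$, then $|h(\alpha\mid\G)-h(\alpha'\mid\G)|$ is bounded by a function of $q$, $m(C)$ and $\delta$ which tends to $0$ with $\delta$. In particular $h(\widehat B\mid\G)\to0$ when $B\subset C$ and $m(B)\to0$.
\item[(R5)] In \eqref{eq:ergdec}, $h(\F\mid\G)$ is the $P$-average of the same quantity computed for $m_\omega$.
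\end{enumerate}

An \emph{additive entropy} is an isomorphism invariant $e$ of ergodic systems, with values in $[0,\infty]$, such that
\[
e(T)=e(\F)+h(\B\mid\F)\qquad\text{for every factor $\F$ of $T$.}
\]
Krengel entropy is additive by the Abramov--Rokhlin formula, and Poisson entropy is additive by \cite[Proposition~7.1]{JMRR}.

We say that $T$ is a \emph{Bernoulli extension} of $\F$ if, for some $A\in\F$ of finite positive measure, $T_A$ is the direct product of its factor $\F\cap A$ and a Bernoulli shift, possibly trivial. The \emph{entropy} of this extension is $h(\B\mid\F)$, that is, $\mu(A)$ times the entropy of the shift.

\begin{lemma}\label{lem:austin}
Let $\F$ be a factor of $T$.
\begin{enumerate}
\item For every $\eps>0$, $T$ is a Bernoulli extension of a factor $\F'\supset\F$ with $h(\F'\mid\F)<\eps$.
\item If $T$ is a Bernoulli extension of $\F$ of entropy $a+b$, where $a,b\in[0,\infty]$, then it is a Bernoulli extension of a factor $\F'\supset\F$ with $h(\F'\mid\F)=a$ and $h(\B\mid\F')=b$.
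\end{enumerate}
\end{lemma}

\begin{proof}
Let $A\in\F$ have finite positive measure. Since $\phi_A$ is $\F$-measurable, every factor of $T_A$ containing $\F\cap A$ is the trace on $A$ of a factor of $T$. Austin \cite[Theorem~A]{Austin} proved that any factor of an ergodic probability-preserving automorphism can be enlarged, by arbitrarily small relative entropy, to a factor over which the automorphism is relatively Bernoulli. This gives (1). By Ornstein's theorem \cite{Ornstein}, a Bernoulli shift is the product of two Bernoulli shifts of any prescribed entropies with the right sum. This gives (2).
\end{proof}

\section{Bilateral entropy}

The \emph{bilateral entropy} $\hbi(T)$ is the supremum of $H_\mu(\alpha\mid\alpha^\pm)$ over all local partitions $\alpha$. It is clearly at most $\min(\hpa(T),\hpa(T^{-1}))$. For a stationary process, the entropy of one symbol given all the others is known as the erasure entropy \cite{VW,vEV}.

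\begin{theorem}\label{thm:bilateral}
We have $\hbi(T)=\sup_\F h(\B\mid\F)$, where $\F$ ranges over the factors of $T$. For every $0<t<\hbi(T)$, $T$ is a Bernoulli extension of entropy $t$ of one of its factors.
\end{theorem}

\begin{proof}
Suppose that $0<t<h(\B\mid\F)$. By Lemma~\ref{lem:austin}, $T$ is a Bernoulli extension of entropy $t$ of some factor $\F'$. Let $\xi$ be a finite partition of the corresponding set $A\in\F'$ which is an independent generator of the Bernoulli shift, and let $\alpha=\xi\cup\{A^c\}$. On $A$, the partition $\xi$ is independent of $\alpha^\pm\vee\F'$. Hence
\[
H_\mu(\alpha\mid\alpha^\pm)\ge H_\mu(\alpha\mid\alpha^\pm\vee\F')=t .
\]
It remains to prove that $H_\mu(\alpha\mid\alpha^\pm)\le\sup_\F h(\B\mid\F)$ for every local partition $\alpha$.

Put $\E=\alpha^\pm$. Let $M_0$ be an atom of $\alpha$ of finite positive measure. As $\widehat\alpha$ is non-atomic, we can choose inductively $M_{k+1}$ as the intersection of $M_k$ with an atom of some $T^{-n}\alpha$, in such a way that $0<\mu(M_{k+1})\le\mu(M_k)/2$. Thus $M_k=\bigcap_{n\in N_k}T^{-n}a_n$ with $a_n\in\alpha$ and $|N_k|\le k+1$. The sets $U_k=\bigcup_{n\in N_k}T^nM_k$ have summable measures, so $1_{U_k}\to0$ and $\mu(U_k\mid\E)\to0$ almost everywhere.

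For $n\notin N_k$ the set $T^nM_k$ belongs to $\E$. So $\E\vee\widehat{M_k}$ is generated by $\E$ and a finite partition having $U_k^c$ as an atom. On this atom,
\[
\mu(a\mid\E\vee\widehat{M_k})=\frac{\mu(a\setminus U_k\mid\E)}{\mu(U_k^c\mid\E)}\qquad(a\in\alpha).
\]
Therefore $\mu(a\mid\E\vee\widehat{M_k})\to\mu(a\mid\E)$ almost everywhere, and Fatou's lemma gives
\[
\liminf_k H_\mu(\alpha\mid\E\vee\widehat{M_k})\ge H_\mu(\alpha\mid\E).
\]
Finally, for $C\in\widehat{M_k}$ of finite measure, let $\alpha_C$ consist of $C^c$ and the traces on $C$ of the atoms of $\alpha$. Since $\alpha_C^+\subset\E\vee\widehat{M_k}$, (R3) shows that $h(\B\mid\widehat{M_k})\ge H_\mu(\alpha_C\mid\E\vee\widehat{M_k})$. The right-hand side increases to $H_\mu(\alpha\mid\E\vee\widehat{M_k})$ as $C\uparrow X$.
\end{proof}

\section{Joining entropy}\label{sec:joining}

We now allow the conditioning factor to live outside $T$. The \emph{joining entropy} of $T$ is
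\[
\hjo(T):=\sup h(\B\mid\G),
\]
where the supremum is over all ergodic extensions of $T$ and all their factors $\G$. By Theorem~\ref{thm:bilateral}, $\hbi\le\hjo$.

\begin{lemma}\label{lem:thin}
Let $\F$ and $\G$ be factors of an ergodic system, let $A\in\F$ have finite positive measure, and let $\delta>0$. There is a set $W\subset A$ of positive measure with $h(\widehat W\mid\F)<\delta$ and $h(\widehat W\mid\G)<\delta$.
\end{lemma}

\begin{proof}
Choose $C\in\G$ of finite measure with $m(A\cap C)>0$. By (R4), any small enough subset of $A\cap C$ of positive measure will do.
\end{proof}

\begin{proposition}\label{prop:joining}
\begin{enumerate}
\item If $\F$ is an ergodic factor of a system, ergodic or not, then $h(\F\mid\G)\le\hjo(\F)$ for every factor $\G$ of this system.
\item $\hjo$ is an additive entropy.
\item $\hjo\le e$ for every additive entropy $e$.
\end{enumerate}
\end{proposition}

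\begin{proof}
The first point follows from \eqref{eq:ergdec} and (R5).

Let $\F$ be a factor of $T$. If $\G$ is a factor of an extension of $T$, then by (R1)
\begin{equation}\label{eq:chain}
h(\B\mid\G)=h(\F\mid\G)+h(\B\mid\F\vee\G)\le\hjo(\F)+h(\B\mid\F).
\end{equation}
Conversely, let $\G$ be a factor of an ergodic extension of $\F$. Join this extension with $T$, relatively independently over $\F$. By (R2), the equality in \eqref{eq:chain} reads $h(\B\mid\G)=h(\F\mid\G)+h(\B\mid\F)$, and the left-hand side is at most $\hjo(T)$ by (1). This proves (2).

For (3), let $\G$ be a factor of an ergodic extension of $T$, and apply Lemma~\ref{lem:thin} to $\B$ and $\G$. Then
\[
h(\B\mid\G)\le h(\B\mid\widehat W)+\delta\le e(\B\vee\widehat W)+\delta\le e(T)+2\delta.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:helper}
If $T$ is similar to a system of finite joining entropy, then it is similar to systems of arbitrarily small joining entropy.
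\end{lemma}

\begin{proof}
By transitivity we may assume that $\hjo(T)<\infty$. Choose an ergodic extension of $T$ with a factor $\G$ such that $h(\B\mid\G)>\hjo(T)-\delta$, and apply Lemma~\ref{lem:thin} to $\B$ and $\G$. By (R1), $h(\B\mid\widehat W)>\hjo(T)-2\delta$. Computing the joining entropy of $\B\vee\widehat W$ in two ways, we get
\[
\hjo(\widehat W)+h(\B\mid\widehat W)=\hjo(T)+h(\widehat W\mid\B)<\hjo(T)+\delta .
\]
Hence $\hjo(\widehat W)<3\delta$.
\end{proof}

\section{Factors of small joining entropy}\label{sec:descent}

The set $W$ of the last proof belongs to an extension of $T$, so it is a random subset of $X$. In this section we remove the randomness. Fix $A\in\B$ of finite positive measure. By a \emph{random set} we mean a subset $W\subset A$ of positive measure in some ergodic extension $(\Omega,m,R)$ of $T$. We abbreviate $\hjo(\widehat W)$ to $j(W)$. For a finite $I\subset\ZZ$ and $w\in\{0,1\}^I$, put
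\[
[w]_W:=\{\omega:\ 1_W(R^i\omega)=w_i\text{ for all }i\in I\}.
\]

The first lemma is a version of the usual copying argument of Ornstein theory \cite{Ornstein}.

\begin{lemma}\label{lem:copy}
For every random set $W$ there are sets $B_n\in\B$, contained in $A$, such that for every $w$ and every $f\in L^1(\mu)$,
\begin{equation}\label{eq:copy}
\int_{[w]_{B_n}}f\,d\mu\longrightarrow\int_{[w]_W}f\,dm .
\end{equation}
\end{lemma}

\begin{proof}
Fix finitely many functions $f\in L^1(\mu)$, an integer $\ell$ and $\delta>0$. As $L^1(\mu)$ is separable, it suffices to find $B\subset A$ in $\B$ for which the two sides of \eqref{eq:copy} differ by less than $\delta$, for these $f$ and all $I\subset[-\ell,\ell]$.

Choose $E\in\B$ of positive measure, so small that the integral of each $|f|$ over $V=\bigcup_{|i|\le\ell}T^iE$ is less than $\delta/2$. Let $E_q=E\cap\{\phi_E=q\}$. The sets $T^sE_q$, $0\le s<q$, partition $X$. For $v\in\{0,1\}^{\{0,\dots,q-1\}}$, let $p_v=m([v]_W\mid\B)$. By Lyapunov's convexity theorem, in the form given in \cite{DWW}, there is a partition of $E_q$ into sets $E_{q,v}\in\B$ such that
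\[
\int_{E_{q,v}}g\,d\mu=\int_{E_q}p_v\,g\,d\mu
\]
for all $v$ and for each of the finitely many functions $g=f\circ T^s$ and $g=1_{A^c}\circ T^s$, $0\le s<q$. Let $B$ be the union of the sets $T^sE_{q,v}$ with $v_s=1$. The second family of functions ensures that $B\subset A$. The first ensures that the two integrals in \eqref{eq:copy} have the same contribution from $T^sE_q$ whenever $\ell\le s<q-\ell$. All the other sets $T^sE_q$ lie in $V$.
\end{proof}

We call $(B_n)$ a sequence of \emph{copies} of $W$. Note that $\mu(B_n\triangle B)\to m(W\triangle B)$ for every $B\subset A$ in $\B$. We have no control on $j(B_n)$, which depends on arbitrarily long return times. The next lemma recovers this control, at the price of deleting a small random part of $B_n$.

\begin{lemma}\label{lem:step}
Let $(B_n)$ be copies of a random set $W$. Let $\Z$ be a factor of another ergodic extension of $T$, and let $D\in\Z$ be a set of finite measure such that all the sets $B_n\cap D$ have positive measure. Then
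\[
\limsup_n j(B_n\cap D)\le j(W)+\hjo(\Z).
\]
\end{lemma}

\begin{proof}
Join the two extensions relatively independently over $\B$, and call the result $(\Omega,m,R)$. Consider the partitions
\[
\gamma=\{W\cap D,\ D\setminus W,\ D^c\},\qquad\gamma_n=\{B_n\cap D,\ D\setminus B_n,\ D^c\}.
\]
By Proposition~\ref{prop:joining}(1), $h(\gamma\mid\Z)\le h(\widehat W\mid\Z)\le j(W)$.

Let $\delta>0$. By (R3) and martingale convergence on $D$, there are an integer $\ell$ and a finite $\Z$-measurable partition $\zeta$ of $D$ such that
\begin{equation}\label{eq:finite}
m(D)\,H_{m(\cdot\mid D)}\Bigl(\gamma\Bigm|\zeta\vee\bigvee_{i=1}^{\ell}R^{-i}\gamma\Bigr)<h(\gamma\mid\Z)+\delta .
\end{equation}
We may assume that the sets $D\cap R^{-i}D$, $1\le i\le\ell$, are unions of atoms of $\zeta$. The left-hand side of \eqref{eq:finite} is then a continuous function of the numbers $m(G\cap[w]_W)$, with $G\in\zeta$ and $w\in\{0,1\}^{\{0,\dots,\ell\}}$. Put $f_G=m(G\mid\B)\in L^1(\mu)$. By \eqref{eq:copy} and relative independence,
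\[
m(G\cap[w]_{B_n})=\int_{[w]_{B_n}}f_G\,d\mu\longrightarrow\int_{[w]_W}f_G\,dm=m(G\cap[w]_W).
\]
So for large $n$, \eqref{eq:finite} remains true with $\gamma_n$ in place of $\gamma$ on the left, and the left-hand side is then an upper bound for $h(\gamma_n\mid\Z)$. Thus $\limsup_n h(\gamma_n\mid\Z)\le j(W)$.

The partition $\gamma_n$ belongs to the ergodic extension containing $\Z$. By additivity,
\[
j(B_n\cap D)\le\hjo(\Z\vee\widehat{\gamma_n})=\hjo(\Z)+h(\gamma_n\mid\Z).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:lsc}
Let $B\subset A$ be a set of positive measure in $\B$, and let $W_k$ be random sets, in extensions $(\Omega_k,m_k,R_k)$, with $m_k(W_k\triangle B)\to0$. Then $j(B)\le\liminf_k j(W_k)$.
\end{lemma}

\begin{proof}
Let $\G$ be a factor of an ergodic extension of $\widehat B$. Let $\alpha$ be a local partition with core $C\in\G$, whose atoms are Boolean combinations of finitely many sets of $\G$ and finitely many translates of $B$. By (R3) and (R4), $h(\widehat B\mid\G)$ is the supremum of $h(\alpha\mid\G)$ over such partitions.

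Join this extension with $\Omega_k$, relatively independently over $\widehat B$. Replacing $B$ by $W_k$ in the description of $\alpha\cap C$ gives a partition $\alpha_k$ with core $C$, which differs from $\alpha$ on a set of measure $O(m_k(W_k\triangle B))$. By (R4) and Proposition~\ref{prop:joining}(1),
\[
h(\alpha\mid\G)\le h(\alpha_k\mid\G)+o(1)\le h(\widehat{W_k}\mid\G)+o(1)\le j(W_k)+o(1).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:descent}
If $T$ is similar to a system of finite joining entropy, then $T$ has factors of arbitrarily small joining entropy.
\end{proposition}

\begin{proof}
Let $\eps>0$. By Lemma~\ref{lem:helper}, for each $k\ge0$ there is an ergodic extension of $T$ with a factor $\Z_k$ such that $\hjo(\Z_k)<2^{-k-2}\eps$. We write $m$ for the measure of any of these extensions. Lemma~\ref{lem:thin} gives a random set $W_0$ with $h(\widehat{W_0}\mid\Z_0)<\eps/4$, so that $j(W_0)<\eps/2$. Put $\theta=m(W_0)$ and $\eta_k=2^{-k-3}\theta$. For $k\ge1$, choose $D_k\in\Z_k$ of finite measure with $m(A\setminus D_k)<\eta_k$.

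We construct by induction sets $B^k\subset A$ in $\B$ such that, with $W_k=B^k\cap D_k$,
\begin{enumerate}
\item[(i)] $\mu(B^1)>\theta/2$, and $\mu(B^k\triangle B^{k-1})<\eta_{k-1}$ for $k\ge2$;
\item[(ii)] $j(W_k)<j(W_{k-1})+2^{-k-1}\eps$.
\end{enumerate}
Since $\sum_{k\ge1}\eta_k=\theta/8$, condition (i) implies $\mu(B^k)>3\theta/8$, and so $W_k$ has positive measure. Given $W_{k-1}$, we take for $B^k$ a far enough term of a sequence of copies of $W_{k-1}$. Then (i) holds, because $m(W_0)=\theta$ and $m(W_{k-1}\triangle B^{k-1})<\eta_{k-1}$ for $k\ge2$. Condition (ii) holds by Lemma~\ref{lem:step}.

By (i), the sets $B^k$ converge in measure to a set $B\in\B$ with $\mu(B)\ge3\theta/8$, and $m(W_k\triangle B)\to0$. By (ii), $j(W_k)<\eps$ for all $k$. Lemma~\ref{lem:lsc} gives $\hjo(\widehat B)\le\eps$.
\end{proof}

\section{The weak Pinsker theorem}

\begin{theorem}\label{thm:main}
Let $e$ be Krengel entropy, Poisson entropy, or any other additive entropy. Let $T$ and $S$ be similar ergodic systems, and let $e(S)<t<e(T)$. Then $T$ is a Bernoulli extension of a factor $\F$ with $e(\F)=t$.
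\end{theorem}

\begin{proof}
Choose $\eps>0$ with $e(S)+2\eps<t$. By Proposition~\ref{prop:joining}(3), $\hjo(S)$ is finite. So Proposition~\ref{prop:descent} gives a factor $\F_0$ of $T$ with $\hjo(\F_0)<\eps$. In a common ergodic extension, in which $S$ appears as a factor $\G$, we have
\begin{equation}\label{eq:compare}
e(\F_0)\le e(\F_0\vee\G)=e(S)+h(\F_0\mid\G)\le e(S)+\hjo(\F_0).
\end{equation}
By Lemma~\ref{lem:austin}(1), $T$ is a Bernoulli extension of a factor $\F_1$ with $e(\F_1)<e(S)+2\eps<t$. The entropy of this extension is $e(T)-e(\F_1)$. It remains to apply Lemma~\ref{lem:austin}(2) with $a=t-e(\F_1)$.
\end{proof}

For an additive entropy $e$, define the similarity invariant
\[
e^\infty(T):=\inf\{e(S):\ S\text{ similar to }T\}.
\]

\begin{corollary}\label{cor:inf}
The infimum of $e(\F)$ over the factors of $T$ is $e^\infty(T)$. In particular, having a factor of finite entropy and having factors of arbitrarily small entropy are similarity invariants, both for Krengel and for Poisson entropy.
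\end{corollary}

\begin{theorem}\label{thm:decomposition}
Assume that $T$ is similar to a system of finite joining entropy, for instance to a system of finite Krengel entropy or of finite Poisson entropy. Then:
\begin{enumerate}
\item $\hbi(T)=\hjo(T)$, and $\hbi(T)=\hbi(\F)+h(\B\mid\F)$ for every factor $\F$;
\item $T$ is a Bernoulli extension of factors of arbitrarily small bilateral entropy;
\item $e(T)=\hbi(T)+e^\infty(T)$ for every additive entropy $e$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\eps>0$. By Proposition~\ref{prop:descent} and Lemma~\ref{lem:austin}(1), $T$ is a Bernoulli extension of a factor $\F_0$ with $\hjo(\F_0)<\eps$. This proves (2). By Theorem~\ref{thm:bilateral} and additivity,
\[
h(\B\mid\F_0)\le\hbi(T)\le\hjo(T)\le h(\B\mid\F_0)+\eps .
\]
Hence $\hbi(T)=\hjo(T)$. The hypothesis also holds for every factor of $T$, so (1) follows from Proposition~\ref{prop:joining}(2). Finally, \eqref{eq:compare} is valid for every $S$ similar to $T$, so $e^\infty(T)\le e(\F_0)\le e^\infty(T)+\eps$. Since $e(T)=e(\F_0)+h(\B\mid\F_0)$, we obtain (3).
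\end{proof}

\section{A prime $K$-automorphism}\label{sec:prime}

Following Parry \cite{ParryK}, $T$ is a \emph{$K$-automorphism} if there is a $\sigma$-finite $\C$ such that $T^{-1}\C\subset\C$, $T^n\C\uparrow\B$, and $\bigcap_nT^{-n}\C$ is trivial. Such a transformation is remotely infinite in the sense of \cite{JMRR}. We say that $T$ has \emph{minimal self-joinings} if every $T\times T$-invariant measure whose marginals are multiples of $\mu$ is carried by the graphs of the powers of $T$. It is \emph{prime} if $\B$ is its only factor.

\begin{theorem}\label{thm:prime}
For every $h\in(0,\infty]$ there is an ergodic system $T$ such that:
\begin{enumerate}
\item $T$ has minimal self-joinings and is prime;
\item $\hpa(T)=\hpa(T^{-1})=\hkr(T)=h(T_*)=h$;
\item $T$ and $T^{-1}$ are $K$-automorphisms.
\end{enumerate}
In particular $\hbi(T)=0$, and every system similar to $T$ has Krengel and Poisson entropy at least $h$.
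\end{theorem}

The last sentence follows from (1) and (2), by Theorem~\ref{thm:bilateral} and Corollary~\ref{cor:inf}.

Infinite transformations with minimal self-joinings are known among rank-one systems \cite{RS,Ryzhikov}, which have zero entropy. We borrow from the rank-one theory the use of rapidly growing spacers, found also in the non-quasi-finite example of Aaronson and Park \cite{AP}. Here the spacers record the names of random blocks. They do so through parity checks, so that they tell nothing new to an observer who knows only the past, or only the future. This is in the spirit of the bilaterally deterministic generators of Ornstein and Weiss \cite{OW}.

\subsection{Cutting and stacking}
Let $k_n=2^{n+3}$, and let $(r_n)_{n\ge0}$ be positive integers. Define finite abelian groups by
\[
G_0=\{0\},\qquad G_{n+1}=G_n^{\,k_n-2}\times(\ZZ/2\ZZ)^{r_n}.
\]
Write $k=k_n$. For $g=(t_2,\dots,t_{k-1},v)\in G_{n+1}$, set $t_0=t_1=t_k=t_{k+1}=0$ and
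\[
w_i(g):=t_{i+1}-t_{i-1}\qquad(1\le i\le k),
\]
and let $u(g)\in\{0,1\}$ be the first coordinate of $v$. For $1\le i\le k$ we have
\begin{equation}\label{eq:parity}
t_i=w_{i-1}+w_{i-3}+\cdots=-w_{i+1}-w_{i+3}-\cdots,
\end{equation}
the sums being restricted to indices in $[1,k]$. Hence both $(w_1,\dots,w_{k-2},v)$ and $(w_3,\dots,w_k,v)$ parametrize $G_{n+1}$ bijectively. In particular, if $g$ is uniform in $G_{n+1}$, each $w_i(g)$ is uniform in $G_n$.

Put $b_n=1/(k_0\cdots k_{n-1})$. Tower $n$ has one column for each \emph{name} $g\in G_n$, of height $L_n$ and width $b_n/|G_n|$. Tower $0$ is $A=[0,1)$, with $L_0=1$. Choose a bijection $\iota_n$ from $\{1,\dots,k_n\}\times G_n$ onto $\{1,\dots,k_n|G_n|\}$ such that $\iota_n(i,t)<\iota_n(i',t')$ whenever $i<i'$, and set
\[
p_n(i,t):=10L_n\,2^{\iota_n(i,t)},\qquad L_{n+1}:=10L_n\,2^{k_n|G_n|+1}.
\]
The column named $g\in G_{n+1}$ contains $k_n$ slices of columns of tower $n$. The $i$-th one is a slice of the column named $w_i(g)$, and its base is placed at height $p_n(i,t_i)+u(g)$. All the other levels are spacers. Since each $w_i$ is equidistributed, this uses up tower $n$ exactly. Let $X_n$ be the union of the levels of tower $n$. We obtain an invertible transformation $T$ of $X=\bigcup X_n$, preserving the infinite Lebesgue measure $\mu$.

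An \emph{$n$-block} of $x$ is a time interval of length $L_n$ during which the orbit of $x$ climbs a column of tower $n$. It has a name in $G_n$. As part of an $(n+1)$-block, it also has an \emph{index} $i$ and a \emph{label} $t_i$. Each $n$-block contains exactly $1/b_n$ visits to $A$. Distinct $n$-blocks are more than $10L_n$ apart.

For $x\in X_n$, the \emph{current} $n$-block is the one containing time $0$. Let $g_n(x)$ and $i_n(x)$ be its name and its index, let $j_n(x)\in[0,L_n)$ be the height of $x$ in tower $n$, and put $u_n=u(g_{n+1})$. Then
\begin{equation}\label{eq:coords}
g_n=w_{i_n}(g_{n+1}),\qquad j_{n+1}=j_n+p_n\bigl(i_n,t_{i_n}(g_{n+1})\bigr)+u_n .
\end{equation}
Under the normalized measure on $X_n$, for each $N\ge n$, the variables $j_n$, $(i_l)_{l\ge n}$ and $g_N$ are independent and uniform. The bits $(u_l)_{l\ge n}$ are independent and uniform as well. The set
\[
\Gamma_n:=\{x\in X_n:\ i_l(x)\ge3\text{ for all }l\ge n\}
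\]
has relative measure $\rho_n:=\prod_{l\ge n}(1-2/k_l)$ in $X_n$, and $\rho_n\to1$.

\begin{lemma}\label{lem:future}
For $x\in X_n$, let $\Phi_n(x)$ consist of $j_n(x)$ and, for all $l\ge n$, of $i_l(x)$, $u_l(x)$ and the names $w_i(g_{l+1}(x))$ with $i>i_l(x)$. Then $\Phi_n$ determines the positions and the names of all the $n$-blocks which follow the current one. On $\Gamma_n$, the name $g_n$ is uniform and independent of $\Phi_n$.
\end{lemma}

\begin{proof}
By the second formula in \eqref{eq:parity}, $\Phi_n$ determines $t_i(g_{l+1})$ for all $l\ge n$ and $i\ge i_l$. By \eqref{eq:coords} it determines every $j_l$, hence the positions and names of the $l$-blocks which follow the current one inside the current $(l+1)$-block. Every later $n$-block lies in one of these.

Now fix $j_n$ and the indices, all at least $3$, and let $N>n$. If $g_{l+1}$ is uniform, the parametrization by $(w_3,\dots,w_{k_l},v)$ shows that $g_l$ is uniform and independent of $u_l$ and the $w_i(g_{l+1})$, $i>i_l$. Starting from $g_N$ and descending, we find that $g_n$ is uniform and independent of all these data for $n\le l<N$. Let $N\to\infty$.
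\end{proof}

By the first formula in \eqref{eq:parity}, the same statement holds for the preceding blocks, with the condition $i_l\le k_l-2$ in place of $i_l\ge3$.

\begin{lemma}
$T$ is conservative and ergodic.
\end{lemma}

\begin{proof}
Every orbit meets $A$, and almost every point of $A$ returns to $A$. Let $E$ be invariant, and let $e_n(g)$ be the proportion of $E$ in the column named $g\in G_n$, which is the same in all levels. By martingale convergence, $e_n(g_n)\to1_E$ in $L^1(A)$. The map $\tau_n=T_A^{1/b_n}$ moves a point of $A$ to the next $n$-block and preserves $E$, so $e_n(g_n)-e_n(g_n\circ\tau_n)\to0$ in $L^1(A)$. On the set $\{i_n\le k_n-3\}$, whose measure tends to $1$, the names $g_n$ and $g_n\circ\tau_n$ are independent and uniform. In the limit, $\mu(A\cap E)\,\mu(A\setminus E)=0$.
\end{proof}

\subsection{Self-joinings}
Let $\lambda$ be $T\times T$-invariant, with marginals $\mu$ and $c\mu$. Its restriction to $A\times X$ is a probability, invariant under the induced map $R$. Put $Q_n=A\times X_n$, so that $Q_n\uparrow A\times X$. Given $(x,y)$, call an $n$-block of $x$ \emph{matched} if it intersects an $n$-block of $y$.

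\emph{Step 1: almost surely, for all large $n$, the current $n$-block of $x$ and at least one other $n$-block of its current $(n+1)$-block are matched.}
Fix $l$. Average $1_{Q_l}(T^sx,T^sy)$ over the visits $s$ of $x$ to $A$ during its current $n$-block. These averages form a reverse martingale in $n$. Their limit is a conditional expectation of $1_{Q_l}$, so it is positive almost everywhere on $Q_l$. For $n\ge l$, an $n$-block containing a visit with $T^sy\in X_l$ is matched, and all $n$-blocks contain the same number of visits. Thus, almost surely on $Q_l$, the proportion of matched $n$-blocks in the current $(n+1)$-block stays bounded away from $0$. Since $k_n\to\infty$, the claim follows.

\emph{Step 2: for such $n$, a matched $n$-block in the current $(n+1)$-block of $x$ has the same index and the same label as the $n$-block of $y$ which it meets.}
Because of the spacing, the current $(n+1)$-block of $x$ meets no $(n+1)$-block of $y$ other than the current one. Take two matched $n$-blocks of $x$ in it, with indices and labels $a_1=(i,t_i)$ and $a_2=(i',t_{i'})$, $i\ne i'$. Let $c_1$ and $c_2$ be the corresponding pairs for the blocks of $y$ which they meet. Then
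\[
\bigl|\bigl(p_n(a_2)-p_n(a_1)\bigr)-\bigl(p_n(c_2)-p_n(c_1)\bigr)\bigr|<2L_n .
\]
Both differences are multiples of $10L_n$, so they are equal. A non-zero difference of two powers of $2$ determines the two exponents. Hence $a_1=c_1$ and $a_2=c_2$.

\emph{Step 3: almost surely, $y$ is in the orbit of $x$.}
By Steps 1 and 2, almost surely $i_n(x)=i_n(y)$ for all $n$ larger than some $n_0$. Consider the event that $1<i_n(x)<k_n$ and that the three points $(x,y)$ and $R^{\pm1/b_n}(x,y)$ lie in $Q_n$. Its probability tends to $1$, so almost surely it occurs infinitely often. When it occurs with $n>n_0$, the blocks of indices $i_n\pm1$ are matched. By Step 2 the labels $t_{i_n\pm1}$ are the same for $x$ and $y$, and therefore
\[
g_n(x)=t_{i_n+1}-t_{i_n-1}=g_n(y).
\]
By \eqref{eq:coords}, it follows that $g_n(x)=g_n(y)$ for all $n>n_0$, and that $d=j_n(y)-j_n(x)$ does not depend on $n>n_0$. So $y$ and $T^dx$ lie in the same level of tower $n$ for all large $n$, which means that $y=T^dx$.

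Since $A$ meets every orbit, $T$ has minimal self-joinings. Let $\F$ be a factor. The relatively independent self-joining over $\F$ is carried by pairs $(x,T^dx)$ whose coordinates have the same image in the factor. As the factor is aperiodic, $d=0$. The joining is therefore the diagonal one, and $\F=\B$. This proves assertion (1) of Theorem~\ref{thm:prime}.

\subsection{The three entropies}
Put $s_n=b_n\log|G_n|$. Then $s_{n+1}=(1-2/k_n)s_n+b_{n+1}r_n\log2$, so that
\[
\lim_ns_n=\lim_n\rho_ns_n=\log 2\sum_{n\ge0}\rho_{n+1}b_{n+1}r_n=:s .
\]
We have $0<s<\infty$ if $r_n=1$, and $s=\infty$ if $r_n=1/b_{n+1}$. Multiplying $\mu$ by a constant multiplies the three entropies by this constant (see \cite[Proposition~8.1]{JMRR} for Poisson entropy). So it is enough to show that they all equal $s$.

Let $\beta_n$ be the local partition whose atoms of finite measure are the bases of the columns of tower $n$, and let $Y_n$ be its core. Its measure is $b_n$. By Lemma~\ref{lem:future}, the trace of $\beta_n^+$ on $Y_n$ is $\Phi_n$-measurable, and
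\[
\hpa(T)\ge H_\mu(\beta_n\mid\beta_n^+)\ge\mu(Y_n\cap\Gamma_n)\log|G_n|=\rho_ns_n .
\]
Thus $\hpa(T)\ge s$, and symmetrically $\hpa(T^{-1})\ge s$.

Next, partition $A$ by marking the first visit to $A$ in each $n$-block with the name of the block, and leaving the other visits unmarked. This partition has entropy $s_n+o(1)$. Under $T_A$ it generates the levels of tower $n$ contained in $A$. The corresponding factors of $T_A$ increase to $\B\cap A$, so $\hkr(T)\le s$.

Finally we argue as in \cite[Proposition~10.1]{JMRR}. The numbers of Poisson points in the $|G_n|$ bases of tower $n$ generate factors of $T_*$ which increase to the whole suspension. A Poisson variable of parameter $z\le1$ has entropy at most $z\log(1/z)+2z$. Hence
\[
h(T_*)\le\liminf_n\bigl(s_n+b_n\log(1/b_n)+2b_n\bigr)=s .
\]
Krengel and Poisson entropy are the same for $T$ and $T^{-1}$, and both dominate Parry entropy. This proves assertion (2).

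\subsection{The $K$ property}
Let $\C$ be generated by the sets $T^{-q}A$, $q\ge0$. It is $\sigma$-finite, and $T^n\C\uparrow\widehat A=\B$ because $T$ is prime. Let $E\in\bigcap_qT^{-q}\C$. We show that $E$ is invariant, hence trivial.

Let $f$ be the indicator of a level of tower $n$, and let $N\ge n+2$. Both $f$ and $f\circ T$ vanish outside $X_{n+1}$, and both are functions of $(g_N,j_N)$ on $X_N$. Let $\sigma$ be the involution of $G_N$ which changes the bit $u$. If $u(g)=0$, the column named $\sigma g$ has the same content as the column named $g$, moved up by one level. Therefore
\[
f(g,j)=(f\circ T)(\sigma g,j)\qquad\text{whenever }u(g)=0 .
\]
Since $E\in T^{-L_N}\C$, the set $E\cap X_N$ is $\Phi_N$-measurable, as are $\Gamma_N$ and $j_N$. By Lemma~\ref{lem:future}, an integral over $E\cap\Gamma_N$ of a function of $(g_N,j_N)$ does not change if $g_N$ is replaced by $\sigma g_N$. It follows that
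\[
\int_{E\cap\Gamma_N\cap\{u_{N-1}=0\}}f\,d\mu=\int_{E\cap\Gamma_N\cap\{u_{N-1}=1\}}f\circ T\,d\mu .
\]
Let $N\to\infty$. Then $\mu(X_{n+1}\setminus\Gamma_N)\to0$, and the independent bits $u_{N-1}$ tend weakly to $1/2$ in $L^2(X_{n+1})$. We get $\int_Ef\,d\mu=\int_Ef\circ T\,d\mu$. As this holds for all levels of all towers, $E=TE$.

The same argument, with the preceding blocks in place of the following ones, applies to $T^{-1}$. The proof of Theorem~\ref{thm:prime} is complete.\qed

\section{Consequences, remarks and questions}\label{sec:remarks}

The two terms in Theorem~\ref{thm:decomposition}(3) can be prescribed independently, the second one being positive and finite. Indeed, a Bernoulli extension of entropy $b$ of the transformation of Theorem~\ref{thm:prime}, with $h<\infty$, has $\hbi=b$ and $\hkr^\infty=h$.

The second term vanishes in the setting where most of the theory of \cite{JMRR} takes place. Recall that $T$ is \emph{quasi-finite} if $\phi_A$ has finite entropy for some set $A$ of finite positive measure, which is then also called quasi-finite.

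\begin{proposition}\label{prop:qf}
Let $T$ be quasi-finite. Then $\hkr^\infty(T)=0$, and $\hbi(T)=\hpa(T)=\hkr(T)=h(T_*)$. Moreover, every factor of $T$ is quasi-finite.
\end{proposition}

\begin{proof}
Let $A$ be quasi-finite, with $\mu(A)=1$. Write $\phi_A=\phi'+\phi''$, where $\phi'=\phi_A1_{\{\phi_A\le r\}}$. The entropy of $\phi''$ tends to $0$ as $r\to\infty$. For $B\subset A$ of positive measure, let $\nu$ be the return time of $T_A$ to $B$, and put
\[
\chi=1_B\cdot\Bigl(1+\sum_{i<\nu}\phi'\circ T_A^i\Bigr).
\]
By Kac's formula $\int\chi\,d\mu\le r+1$. So for fixed $r$, the entropy of $\chi$ tends to $0$ with $\mu(B)$. The function $1_B\phi_B$ is measurable with respect to the factor of $T_A$ generated by $\phi''$ and $\chi$. By Abramov's formula, $\hkr(\widehat B)\le H(\phi'')+H(\chi)$, which can be made arbitrarily small. Thus $\hkr^\infty(T)=0$. The equality of the entropies follows from Theorem~\ref{thm:decomposition} and \cite[Theorem~9.1]{JMRR}.

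Every $B$ as above is quasi-finite. Indeed, let $\pi$ be the law of $\phi_A$, and give the word $(n_0,\dots,n_{l-1})$ the weight $2^{-l}\prod_i\pi(n_i)$. These weights sum to $1$. By Kac's formula, the logarithm of the weight of $(\phi_A\circ T_A^i)_{i<\nu}$ is integrable on $B$. By Gibbs' inequality this word has finite entropy, and it determines $\phi_B$. The set $A_r=\bigcup_{|i|\le r}T^iA$ is also quasi-finite, since its return time is either $1$ or of the form $\phi_A\circ T^{-r}-2r$.

Now let $\F$ be a factor. For $r$ large there is $C\in\F$, of finite positive measure, on which $\mu(A_r\mid\F)\ge3/4$. The set $C'=\{x\in C\cap A_r:\ T_Cx\in A_r\}$ satisfies $\mu(C'\mid\F)\ge1/2$ on $C$, and $\phi_C=\phi_{C\cap A_r}$ on $C'$. Let $\pi'$ be the law of the return time of the quasi-finite set $C\cap A_r$. As $\phi_C$ is $\F$-measurable,
\[
\int_C-\log\pi'(\phi_C)\,d\mu\le2\int_{C'}-\log\pi'(\phi_C)\,d\mu\le2\int_{C\cap A_r}-\log\pi'(\phi_{C\cap A_r})\,d\mu<\infty .
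\]
By Gibbs' inequality again, $C$ is quasi-finite.
\end{proof}

The following corollary was obtained in \cite{JMRR} for the smaller class of log lower bounded systems of \cite{AP}.

\begin{corollary}
Every factor of a quasi-finite, remotely infinite, ergodic system is remotely infinite.
\end{corollary}

\begin{proof}
By \cite[Lemma~2.4]{JMRR}, the Poisson suspension of a remotely infinite system is a $K$-system. Hence no factor has zero Poisson entropy. A given factor is quasi-finite by Proposition~\ref{prop:qf}, so by \cite[Corollary~12.7]{JMRR} it is remotely infinite.
\end{proof}

We close with two questions which are not settled here. Theorems~\ref{thm:bilateral} and~\ref{thm:main} hold for all ergodic systems, but Theorem~\ref{thm:decomposition} leaves out the similarity classes in which every system has infinite joining entropy. Does $\hbi=\hjo$ hold in these classes as well? Secondly, is Parry entropy additive? If it is, Theorem~\ref{thm:main} applies to it without change.

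\end{document}
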